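\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\N{\mathbb N}
\def\D{\mathbb D}\def\p{\mathbb P}\def\KK{\mathbb K}
\def\Qb{\overline{\mathbb Q}}
\def\cE{\mathcal E}\def\cX{\mathcal X}\def\cM{\mathcal M}
\def\cL{\mathcal L}\def\cO{\mathcal O}\def\hh{\mathfrak h}
\def\hc{h_{\mathrm{crit}}}
\DeclareMathOperator{\poly}{Poly}
\DeclareMathOperator{\rat}{Rat}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hil}{Hil}
\DeclareMathOperator{\dir}{Dir}

\begin{document}

\title[Counting post-critically finite maps]{Counting post-critically finite maps on subvarieties of the moduli space}
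\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-special curve of degree $D$ in the space of cubic polynomials contains $O(D^2\log D)$ post-critically finite polynomials. The exponent $2$ is optimal.

This is a case of a quantitative dynamical Andr\'e--Oort theorem for rational maps of any degree and subvarieties of any dimension. In a parameter space of dimension $n$, a set cut out by equations of degree $\delta$ has at most $\delta^{n}$ maximal special subvarieties, up to a constant and a power of $\log\delta$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rational map of degree $d\ge2$ is post-critically finite (PCF) when each of its critical points has a finite orbit. These maps are Zariski dense in the moduli space $M_d$. Baker and DeMarco~\cite{BD} conjectured that a subvariety in which they remain dense must be defined by relations between critical orbits. We ask here how many PCF maps the other subvarieties can contain, in terms of their degree.

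By a \emph{parameter space} we mean an irreducible closed subvariety $\Lambda\subset\A^N$ together with a morphism $\Lambda\to M_d$ with finite fibers, both defined over $\Qb$. One example is the affine variety $M_d$ itself. Another is the plane $\poly_3=\A^2$ of cubic polynomials
\[P_{c,a}(z)=\frac13z^3-\frac c2z^2+a^3~.\]
An irreducible complex subvariety of $\Lambda$ is \emph{special} if its PCF points are Zariski dense in it. Degrees are computed in $\p^N$, and the degree of a reducible set is the sum of the degrees of its components.

Favre and Gauthier~\cite{FG1}, and independently Ghioca and Ye~\cite{GY}, classified the special curves of $\poly_3$. They arise from a preperiodic critical point, a collision of the critical orbits, or a symmetry. Any other curve contains finitely many PCF points. The conjecture was then proved for curves of polynomials by Favre and Gauthier~\cite{FG2}, for curves of rational maps by Ji and Xie~\cite{JX1}, and very recently in all dimensions by Ji and Xie~\cite{JX4}, who also report on two other recent proofs. On the quantitative side, DeMarco, Mavraki and Ye~\cite{DMY} bounded the number and the degrees of the maximal special subvarieties of a subvariety of degree $D$ by a function of $d$ and $D$. To our knowledge no estimate on the growth of this function was available, even for cubic polynomials.

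Our first result determines this growth for curves, up to a logarithm.

\begin{Theorem}\label{thA}
There is a constant $C$ such that every non-special irreducible curve of degree $D\ge2$ in $\poly_3$ contains at most
\[C\,D^2\log D\]
PCF points. The same holds in any parameter space $\Lambda$, with $C=C(\Lambda)$.

For every $D\geq 2$ there is a non-special irreducible curve of degree $D$ in $\poly_3$ containing at least $D(D+3)/2-1$ PCF points.
\end{Theorem}

The bound does not depend on the height of the curve, nor on its field of definition. It follows from a statement valid in all dimensions. For an irreducible $V\subset\A^N$, let $\delta(V)$ be the least integer $\delta\ge2$ such that $V$ is a component of the zero set of a family of polynomials of degree $\le\delta$. If $V\subset\Lambda$, there is a family $f$ of rational maps with marked critical points on a finite cover of a dense open subset of $V$. Two marked points are \emph{related} if the orbit of the pair under $f\times f$ is not Zariski dense in $\p^1\times\p^1$ over the function field. A marked point is \emph{active} if it is not preperiodic over the function field.

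\begin{Theorem}\label{thB}
For any parameter space $\Lambda$ there is a constant $C$ with the following property. If $V\subset\Lambda$ is an irreducible complex subvariety of dimension $k\ge1$ and $\delta=\delta(V)$, the following are equivalent:
\begin{enumerate}
\item $V$ is special;
\item every polynomial of degree $\le C\delta\log\delta$ that vanishes at the PCF points of $V$ vanishes on $V$;
\item there is a set of at most $k$ active critical points such that every active critical point is related to one of them.
\end{enumerate}
\end{Theorem}

The equivalence of (1) and (3) is a form of the theorem of Ji and Xie. What is new is that the weak condition (2) implies them. Our proof does not use~\cite{JX1,JX4}, so it also gives another proof of the conjecture. Theorem~\ref{th:small} below is a stronger version, for points of small height. By a descent we obtain:

\begin{Theorem}\label{thC}
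For any parameter space $\Lambda$ of dimension $n$ there is a constant $C$ with the following property. Let $Y\subset\Lambda$ be cut out by complex polynomials of degree $\le\delta$, with $\delta\ge2$. In the Zariski closure of the set of PCF points of $Y$, the components of codimension $j$ in $\Lambda$ have total degree at most
\[C\,\delta^{j}(\log\delta)^{j(j-1)/2}~.\]
In particular $Y$ has $O(\delta^n(\log\delta)^{n(n-1)/2})$ maximal special subvarieties. The exponent $n$ is optimal when $\Lambda$ is special, for instance when $\Lambda=M_d$.
\end{Theorem}

The proof of Theorem~\ref{thB} has three steps.
\begin{itemize}
\item We prove a height gap on curves in terms of the genus (Theorem~\ref{th:gap}). If two marked points have degree comparable to the genus or larger, and the map varies slowly, then they cannot both have small height infinitely often, unless they are related or the map is exceptional.
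\item We show by Siegel's lemma that if the PCF points of $V$ lie on no hypersurface section of degree about $M$, then $V$ contains many explicit points of critical height $O(\log M/M)$ (Proposition~\ref{prop:prop}).
\item We cover $V$ by curves through these points, and show that their genus is at most $O(\delta+\log M)$ times their degree (Lemma~\ref{lem:genus}). The gap on these curves is thus of order $1/\delta$, and $M\approx\delta\log\delta$ is enough.
\end{itemize}

Several ideas are borrowed. In the first step, the combination of equidistribution, the local rigidity theorem of~\cite{JX2}, and an arithmetic separation from invariant curves is the scheme of Ji and Xie~\cite{JX1}. We replace their renormalization at typical parameters by the hyperbolic uniformization of a punctured curve, which is what makes the argument uniform. That a genus bound produces many holomorphic disks is the principle behind laminar currents~\cite{BLS,DT}; see~\cite{JX3} for its use in parameter spaces. In the second step, counting small points with the absolute Siegel lemma goes back to David and Philippon~\cite{DP}, and Mavraki and Yap~\cite{MY} gave a dynamical version. Products of iterates were used as a basis of polynomials by Baker~\cite{Ba}. The descent is that of Amoroso and Viada~\cite{AV}.

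Our results fall short in two respects. For torsion points in tori, the analogous bounds hold without any logarithm~\cite{BS,Ma}, and it is natural to ask for $O(D^2)$ in Theorem~\ref{thA} and $O(\delta^j)$ in Theorem~\ref{thC}. We can neither prove nor disprove this. The toric proofs use the Galois action on roots of unity, for which we have no substitute. Also, our constants are not effective, because Theorem~\ref{th:gap} is proved by compactness.

\section{Equations of subvarieties}\label{sec:eq}

In this section $V\subset\A^N$ is an irreducible subvariety, over $\C$ or $\Qb$, of dimension $k\ge1$ and degree $D$. We set $r=N-k$ and $\delta=\delta(V)$. The results are classical in substance (see~\cite{CP} for Lemma~\ref{lem:hilb}), and we include their short proofs.

\begin{lemma}\label{lem:reduced}
There are polynomials $G_1,\dots,G_r$ of degree $\le N\delta$ that vanish on $V$ and have independent differentials at its generic point.
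\end{lemma}

\begin{proof}
Assume $r\ge1$. Let $\mathfrak a$ be an ideal sheaf on $\p^N$, generated by forms of degree $\delta$, whose zero set has $\overline V$ as a component. Let $c\le r$ be its log canonical threshold at the generic point of $V$. At the threshold a multiplier ideal is non-trivial and radical, so $\mathcal J=\mathcal J(\mathfrak a^c)$ is the ideal of $V$ near that point. Nadel's theorem~\cite[\S9.4]{La} gives $H^i(\mathcal J(m))=0$ for $i>0$ and $m+N+1>c\delta$. Hence $\mathcal J$ is $N\delta$-regular, and $\mathcal J(N\delta)$ is globally generated.
\end{proof}

Consider $q$ polynomials $G_i(y,u)$, where $u=(u_1,\dots,u_q)$. Write
\[G_i(y,u)-G_i(y,u')=\sum_lm_{il}(y,u,u')(u_l-u'_l)\]
with $\deg m_{il}<\deg G_i$, and set $\Theta=\det(m_{il})$. Then
\begin{equation}\label{eq:bez}
\Theta(y,u,u)=\det(\partial G/\partial u),\qquad \Theta(y,u,u')=0
\end{equation}
where the second identity holds whenever $u\neq u'$ are common zeros of the $G_i(y,\cdot)$.

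We shall also use that a non-degenerate projective variety has degree larger than its codimension. For a big and base point free divisor $\cL$ on a projective variety of dimension $k$, this gives
\begin{equation}\label{eq:h0}
h^0(\cL)\le\cL^k+k~.
\end{equation}

Let $\hil_V(M)$ be the dimension of the space of restrictions to $V$ of polynomials of degree $\le M$. A \emph{divisor of $V$} will mean a closed subset that is empty or of pure dimension $k-1$.

\begin{lemma}\label{lem:hilb}
There is a constant $C=C(N)$ such that:
\begin{enumerate}
\item $\hil_V(M)\ge DM^k/C$ for all $M\ge C\delta$;
\item if $M\ge\delta$, any divisor $E$ of $V$ of degree $\le MD$ lies in a hypersurface of degree $\le CM$ that does not contain $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take general linear coordinates $(y,u)\in\A^k\times\A^r$ and the polynomials of Lemma~\ref{lem:reduced}. A general fiber of $y\colon V\to\A^k$ consists of $D$ points at which $\det(\partial G/\partial u)\neq0$. By~\eqref{eq:bez}, the monomials in $u$ of degree $\le N^2\delta$ span all functions on this fiber. Hence $D$ of them form a basis of the function field of $V$ over that of $\A^k$. Multiplying them by the monomials in $y$ of degree $\le M-N^2\delta$ proves (1).

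Applying~\eqref{eq:h0} to each component of $E$ gives $\hil_E(M')\le kM'^{\,k-1}MD$. By (1) this is less than $\hil_V(M')$ when $M'/M$ is large, which proves (2).
\end{proof}

\begin{lemma}\label{lem:jac}
Let $X$ be a smooth curve and $t\colon X\to\A^N$ a morphism that is birational onto its image, with $t_1$ non-constant. Let $G_1,\dots,G_{N-1}$ vanish on $t(X)$, and set $J=\det(\partial G_i/\partial t_l)_{l\ge2}$. Then $\ord_x(J\circ t)\ge\ord_x(dt_1)$ for all $x\in X$.
\end{lemma}

\begin{proof}
Write $t=(t_1,u)$, and choose a local coordinate $z$ at $x$ with $t_1=t_1(x)+z^p$. If $\omega^p=1$ and $\omega\neq1$, the germs $u(z)$ and $u(\omega z)$ differ, by birationality. By~\eqref{eq:bez}, the germ $\Theta(t_1(z),u(z),u(z'))$ vanishes on the $p-1$ lines $z'=\omega z$. Its restriction $J\circ t$ to the line $z'=z$ therefore vanishes to order at least $p-1$.
\end{proof}

\section{Critical orbits in families}\label{sec:charts}

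In this section we attach divisors to critical orbits, and we build large spaces of polynomials whose values have small height at PCF points. We write $h$ for the absolute logarithmic Weil height and $\hat h_f$ for the canonical height of $f$. The critical height $\hc(f)$ is the sum of the values of $\hat h_f$ at the critical points.

\subsection{Charts}

A rational map is \emph{exceptional} if it is a Latt\`es map or is semiconjugate to a monomial map. Such maps are PCF, and they form finitely many points and curves in $M_d$, see~\cite{Mi}. Their Zariski closure $\cE$ is defined over $\Q$. By Thurston's theorem~\cite{DH}, all PCF points of $M_d\setminus\cE$ are algebraic. By Ingram's theorem~\cite{In}, there is a constant $C$ such that $h([f])\le C(1+\hc(f))$ on $(M_d\setminus\cE)(\Qb)$.

A \emph{chart} is a smooth irreducible closed subvariety $Z\subset\A^N$ over $\Qb$, of positive dimension, with the following data.
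\begin{itemize}
\item A pair $F_t$ of binary forms of degree $d$, whose coefficients are polynomials in $t\in\A^N$ and whose resultant does not vanish on $Z$. It defines a family $f_t$.
\item Pairs of polynomials $\Phi_{j}(t)$, $1\le j\le2d-2$, that are never $(0,0)$ on $Z$ and represent the critical points $c_j(t)$ of $f_t$.
\end{itemize}
We require that $Z\to M_d$ has finite fibers and avoids $\cE$, and that
\begin{equation}\label{eq:ingram}
h(t)\lesssim1+\hc(t)\quad\text{on }Z(\Qb)~.
\end{equation}
Unless otherwise stated, \emph{constants, including those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on the chart.}

Let $\Lambda'\subset\Lambda$ be an irreducible subvariety over $\Qb$, of positive dimension, that is not mapped into $\cE$. Then a dense open subset of $\Lambda'$ is the image of a chart by a finite morphism over $M_d$. Indeed, choose $F$ and the $\Phi_j$ over a finite extension of $\Qb(\Lambda')$ and spread them out. After shrinking, $Z$ is smooth and finite over an affine locally closed subset of $M_d$. Then $h(t)\lesssim1+h([f_t])$, and Ingram's theorem gives~\eqref{eq:ingram}.

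We now fix a chart $Z$, and set $\Phi_{j,n}=F_t^n(\Phi_j)$. This is a pair of polynomials on $\A^N$ of degree $\lesssim d^n$. By the Nullstellensatz there is an integer $\kappa$, larger than the degrees in $t$ of $F_t$ and $\Phi_j$, with the following property. If $t$ is a point of $Z$ over a non-Archimedean field whose norm is trivial on $\Qb$, and $\|t\|=\max\{1,|t_l|\}$, then for all pairs $\Phi$ over this field
\begin{equation}\label{eq:null}
\|t\|^{-\kappa}\|\Phi\|^d\le\|F_t(\Phi)\|\le\|t\|^\kappa\|\Phi\|^d,\qquad
\|t\|^{-\kappa}\le\|\Phi_j(t)\|\le\|t\|^\kappa~.
\end{equation}
The arithmetic analogue is the estimate of Call and Silverman~\cite{CS},
\begin{equation}\label{eq:CS}
|\hat h_{f_t}(z)-h(z)|\lesssim1+h(t)~.
\end{equation}

\subsection{Divisors attached to critical orbits}

Let $V\subset Z$ be an irreducible subvariety over $\Qb$, of dimension $k\ge1$ and degree $D$. We work on a smooth projective model $V'\to\overline V$, isomorphic over the smooth locus of $V$, on which the finitely many maps $f^n(c_j)$ under consideration are morphisms to $\p^1$.

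A vector $\Phi$ of functions defines a divisor whose coefficient along a prime divisor $E$ is $-\min_l\ord_E\Phi_l$. Let $H$ be the divisor defined by $(1,t_1,\dots,t_N)$, and $B_{j,n}$ the one defined by $\Phi_{j,n}$. These divisors are base point free and supported at infinity. We have $H^k=D$. The square of $B_{j,n}$ is numerically trivial, since its class is pulled back from $\p^1$ by $f^n(c_j)$. By~\eqref{eq:null}, $B_{j,0}$ and $B_{j,n+1}-dB_{j,n}$ lie between $-\kappa H$ and $\kappa H$. Hence, for $m\le n$,
\begin{equation}\label{eq:B}
-\kappa H\le d^{m-n}B_{j,n}-B_{j,m}\le\kappa H,\qquad B_{j,n}\le2\kappa d^nH~.
\end{equation}
It follows that there is a number $\rho_j\in[0,2\kappa]$ such that
\begin{equation}\label{eq:rho}
|B_{j,m}\cdot H^{k-1}-d^m\rho_jD|\le\kappa D\quad\text{for all }m~.
\end{equation}

We have $\rho_j>0$ if and only if $c_j$ is active on $V$. Indeed $\rho_jD$ is the canonical height of $c_j$ over the function field of a very general complex curve section of $V$. In a non-isotrivial family this height vanishes exactly at preperiodic points, see~\cite{DeM}. We define the \emph{normalized critical height} on $V(\Qb)$ by
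\[\hh(t)=\sum_{\rho_j>0}\frac{\hat h_{f_t}(c_j(t))}{\rho_j}~.\]
It vanishes at PCF points, and
\begin{equation}\label{eq:hh}
\hc\le2\kappa\,\hh,\qquad h(t)\lesssim1+\hh(t)~.
\end{equation}

\begin{lemma}\label{lem:big}
There are constants $n_0$ and $c>0$ such that for every $V$ and $n\ge n_0$ there is a set $I$ of $k$ indices of active critical points for which
\[\prod_{i\in I}B_{i,n}\ge c\,d^{nk}D,\qquad\text{and}\qquad\sum_{i\in I}B_{i,n}-c\,d^nH\ \text{ is big.}\]
\end{lemma}

\begin{proof}
By~\eqref{eq:ingram} and~\eqref{eq:CS}, there is $c_1>0$ such that for large $n$
\[\sum_jh(f_t^n(c_j(t)))\ge c_1d^nh(t)-O(d^n)\quad\text{on }Z(\Qb)~.\]
Set $B=\sum_jB_{j,n}$. Letting $h(t)\to\infty$ along a curve, we get $B\cdot X\ge c_1d^nH\cdot X$ for every irreducible curve $X\subset V'$ over $\Qb$ that does not lie at infinity. We apply this to general complete intersections of members of $|B|$ and $|H|$, and obtain $B^k\ge(c_1d^n)^kD$. Expanding $B^k$ gives a set $I$ satisfying the first inequality.

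Set $\beta=\sum_{i\in I}B_{i,n}$. Then $\beta^k\gtrsim d^{nk}D$, while $\beta^{k-1}\cdot H\lesssim d^{n(k-1)}D$ by~\eqref{eq:B}. Siu's criterion~\cite[Theorem~2.2.15]{La} states that $\beta-xH$ is big if $\beta^k>kx\,\beta^{k-1}\cdot H$. This gives the second assertion. Finally the first inequality and~\eqref{eq:B} imply $B_{i,n}\cdot H^{k-1}\gtrsim d^nD$ for $i\in I$, so $\rho_i>0$ if $n_0$ is large.
\end{proof}

For $i\in I$, let $X_i=\prod_{l\in I\setminus\{i\}}B_{l,n}$. It is the class of a general fiber of the map $(f^n(c_l))_{l\in I\setminus\{i\}}$, and is $V'$ itself if $k=1$. The lemma and~\eqref{eq:B} give
\begin{equation}\label{eq:Xi}
H\cdot X_i\asymp d^{n(k-1)}D,\qquad B_{i,n}\cdot X_i\asymp d^n\,H\cdot X_i~.
\end{equation}

\subsection{Polynomials with values of small height}

At a PCF point, the vector of all monomials of degree $\le M$ has height $O(M)$. The next result replaces $M$ by $\log M$.

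\begin{proposition}\label{prop:basis}
There is a dense open set $Z^\circ\subset Z$ such that for every $M\ge2$ there is a finite family $w$ of polynomials of degree $\lesssim M$ with the following properties.
\begin{enumerate}
\item If $V$ meets $Z^\circ$, the restriction of $w$ to $V$ spans a space of dimension at least $\hil_V(M)$.
\item If $t\in Z(\Qb)$ and $w(t)\neq0$, the projective point $w(t)$ satisfies
\[h(w(t))\lesssim M\,\hc(t)+(1+h(t))\log M~.\]
\end{enumerate}
\end{proposition}

\begin{proof}
We work on models $Z'$ of $Z$. Set $B_n=\sum_jB_{j,n}$ and $\kappa_1=(2d-2)\kappa$. By Lemma~\ref{lem:big} there are $n_1$, $m\ge1$, and a non-zero function $\xi\in H^0(m(B_{n_1}-(\kappa_1+1)H))$. Let $n$ be the least integer such that $M':=d^{n-n_1}\ge M$. Since $M'B_{n_1}\le B_n+\kappa_1M'H$, we have
\begin{equation}\label{eq:xi}
\xi^{M'}Q\in H^0(mB_n)\quad\text{for every polynomial $Q$ of degree}\le M~.
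\end{equation}

The space of top-degree forms $R_s=H^0(K_{Z'}+sH)$ does not depend on the model. It is the space of sections of the $s$-th twist of a fixed non-zero coherent sheaf on $\overline Z$. Hence there is $s_0\ge1$ such that $R_{s_0}\ne0$ and each $R_{s_0+s}$ is spanned by the products of $R_{s_0}$ with polynomials of degree $\le s$. Fix a basis $(\eta_l)$ of $R_{s_0}$, and a non-zero $q\in\cO(Z)$ such that all $q\eta_l/\eta_1$ are regular on $Z$.

Let $\cL$ be nef and big, and $B=B_{j,l}$. The pair $\Phi_{j,l}$ gives an exact sequence
\[0\to\cO(K_{Z'}+\cL)\to\cO(K_{Z'}+\cL+B)^{2}\to\cO(K_{Z'}+\cL+2B)\to0~.\]
We have $H^1(K_{Z'}+\cL)=0$ by the Kawamata--Viehweg theorem~\cite[Theorem~4.3.1]{La}. Thus every section of $K_{Z'}+\cL+2B$ is a combination of the two components of $\Phi_{j,l}$, with coefficients in $H^0(K_{Z'}+\cL+B)$.

Start from $K_{Z'}+s_0H+mB_n$, and split off in this way $m-1$ copies of each $B_{j,n}$. Enlarge the remaining copy to $dB_{j,n-1}+\kappa H$, split off $d-1$ copies of $B_{j,n-1}$, and continue. At the end, enlarge $B_{j,0}$ to $\kappa H$. We find that $H^0(K_{Z'}+s_0H+mB_n)$ lies in the span of the spaces $\pi\cdot R_{s_0+\kappa_1(n+1)}$. Here $\pi$ ranges over the products of $m-1$ components of each $\Phi_{j,n}$ and $d-1$ components of each $\Phi_{j,l}$ with $l<n$.

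Let $w$ be the family of all products $(q\eta_l/\eta_1)\,t^\alpha\,\pi$ with $|\alpha|\le\kappa_1(n+1)$. Their degrees are $\lesssim d^n\lesssim M$. Multiplying~\eqref{eq:xi} by $\eta_1$, we see that their span on $Z$ contains $q\xi^{M'}Q$ whenever $\deg Q\le M$. This proves (1), with $Z^\circ=\{q\xi\ne0\}$. The point $w(t)$ is a Segre product, so its height is at most
\[(m-1)\sum_jh(f_t^n(c_j))+(d-1)\sum_{j,\ l<n}h(f_t^l(c_j))+O(n)(1+h(t))~.\]
By~\eqref{eq:CS} this is at most $md^n\hc(t)+O(n)(1+h(t))$, which proves (2).
\end{proof}

\section{A height gap on curves}\label{sec:gap}

This section does not use charts. We embed the space $\rat_d$ of rational maps of degree $d$ as a closed subvariety of some $\A^s$ over $\Q$. Let $W_e\subset\rat_d\times\p^1\times\p^1$ be the set of triples $(f,z,z')$ such that $[f]\in\cE$, or the orbit of $(z,z')$ under $f\times f$ lies on a curve of bidegree $(e,e)$. The last condition is the vanishing of a family of determinants. So $(W_e)$ is an increasing sequence of closed algebraic sets defined over $\Q$.

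Let $X$ be a smooth irreducible projective curve over $\Qb$, with a rational map $\tau\colon X\dashrightarrow\rat_d$ and two functions $a,b\colon X\to\p^1$. We write $\deg\tau$ for the degree of the pull-back of a hyperplane of $\p^s$.

\begin{theorem}\label{th:gap}
For every $A\ge1$ there are $\varepsilon>0$ and $e\ge1$, depending only on $d$ and $A$, with the following property. Assume that for some $\Delta\ge1$
\[\operatorname{genus}(X)\le\Delta,\qquad\deg\tau\le\varepsilon\Delta,\qquad \deg a,\ \deg b\in[\Delta/A,A\Delta]~,\]
and that infinitely many $x\in X(\Qb)$ satisfy
\begin{equation}\label{eq:smallpts}
h(\tau(x))\le A,\qquad\hat h_{\tau(x)}(a(x))+\hat h_{\tau(x)}(b(x))\le\varepsilon~.
\end{equation}
Then $(\tau,a,b)$ maps $X$ into $W_e$.
\end{theorem}

We rely on the following rigidity theorem, in which $\mu_f$ is the measure of maximal entropy. It is the holomorphic case of~\cite[Theorem~1.7]{JX2}, for one map and this measure.

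\begin{theorem}[Ji--Xie]\label{th:JX}
Let $f$ be a non-exceptional rational map, and let $\sigma$ be an injective holomorphic map on a small disk $U$ centered on the Julia set. If $\sigma^*\mu_f$ is a positive multiple of $\mu_f|_U$, then the graph of $\sigma$ lies in an irreducible algebraic curve that is preperiodic under $f^p\times f^q$, for some $p,q\ge1$.
\end{theorem}

Here necessarily $p=q$, since the degree of the self-map of a periodic curve can be computed through either projection. The forward orbit of the curve under $f\times f$ is thus a finite union of curves.

The rest of the section proves Theorem~\ref{th:gap} by contradiction. Fix $A$, and for each $j\ge1$ take a counterexample with $\varepsilon=1/j$ and $e=j$. We mostly omit the index $j$, and we pass to subsequences freely. Implied constants are independent of $j$.

\subsection{Equidistribution with an error term}

Let $\KK$ be a number field of definition of $(X,\tau,a,b)$, and set $v=[\KK:\Q]\Delta$. Let $\cX$ be the disjoint union of the Riemann surfaces attached to all embeddings $\KK\to\C$. Take a sequence of distinct points satisfying~\eqref{eq:smallpts}, and let $\nu$ be a limit of the probability measures on $\cX$ carried by their conjugates over $\Q$. By semicontinuity,
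\begin{equation}\label{eq:tight}
\int\log^+\|\tau\|\,d\nu\le A~.
\end{equation}
In particular $\nu$ is carried by the set $\cX'$ where $\tau$ is finite.

Let $T$ be the Green current of the universal family on $\rat_d(\C)\times\p^1(\C)$. It has continuous local potentials, and its slice over $f$ is $\mu_f$. Write $a_m(x)=\tau(x)^m(a(x))$. The limit $\hat d_a=\lim d^{-m}\deg a_m$ equals $\deg a+O(\deg\tau)$. We may therefore assume that $\lambda_a=\Delta/\hat d_a$ has a finite positive limit $\lambda_a^\infty$ as $j\to\infty$. Set $\mu_a=\lambda_a(\tau,a)^*T$, a measure without atoms on $\cX'$. Define $\lambda_b$, $\lambda_b^\infty$ and $\mu_b$ in the same way, and write $\dir(\psi)=\int d\psi\wedge d^c\psi$.

\begin{lemma}\label{lem:equi}
For every real $\psi\in C_c^\infty(\cX')$, we have
\[\Big|\int\psi\,d\nu-\frac1v\int\psi\,d\mu_a\Big|\le\Big(\frac{2\lambda_a\,\varepsilon\dir(\psi)}{v}\Big)^{1/2},\]
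and likewise for $b$.
\end{lemma}

\begin{proof}
We use the fundamental inequality on curves (\cite[Proposition~3.3.3]{Au}, \cite[Proposition~4.1]{CL}). Let $\bar L$ be an ample line bundle with an integrable adelic metric, not necessarily semi-positive. Then along any sequence of distinct points, the absolute height satisfies $\liminf h_{\bar L}\ge\bar L^2/(2[\KK:\Q]\deg L)$.

Averaging $\psi$ under complex conjugation changes neither integral and does not increase $\dir(\psi)$. So assume $\psi$ invariant. Pull back $\cO(1)$ by $a_m$, with the metric that defines $h$. This pull-back has self-intersection zero, and its curvature $\mu_m$ is the pull-back of the Haar measure of the unit circle. Multiply the Archimedean metric by $\exp(-y\psi)$, for a real number $y$. At our points $h(a_m(x))\le d^m\varepsilon+O(1)$. With $v_m=[\KK:\Q]\deg a_m$, the fundamental inequality reads
\[d^m\varepsilon+O(1)+y\int\psi\,d\nu\ \ge\ \frac{y}{v_m}\int\psi\,d\mu_m-\frac{y^2\dir(\psi)}{2v_m}~.\]
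We optimize in $y$ and let $m\to\infty$. Since $d^{-m}\mu_m\to(\tau,a)^*T$ on $\cX'$ and $d^{-m}v_m\to v/\lambda_a$, the lemma follows.
\end{proof}

By~\eqref{eq:tight}, the measures $\theta_j=(\tau,a,b)_*\nu$ are tight. We may assume that they converge to a probability measure $\theta$ on $\rat_d(\C)\times\p^1(\C)^2$.

\begin{lemma}\label{lem:null}
We have $\theta(W_e)=0$ for every $e$.
\end{lemma}

\begin{proof}
The set $W_e$ is defined by finitely many polynomials with integer coefficients, homogeneous in each of the two projective variables. For $j\ge e$ it does not contain the image of $X$. So one of these polynomials, say $Q$, is not identically zero on $X$ for infinitely many $j$. If $Q$ has degrees $(p,q,q')$, set
\[\|Q\|(f,z,z')=\frac{|Q(f,z,z')|}{\max\{1,\|f\|\}^p\,\|z\|^q\,\|z'\|^{q'}}~,\]
using the maximum norms. This function is bounded, and its analogue at a finite place is at most $1$. By the product formula, the mean of $-\log\|Q\|$ over the conjugates of a point $x$ where $Q\neq0$ is at most $p\,h(\tau(x))+q\,h(a(x))+q'h(b(x))$. Under~\eqref{eq:smallpts} this is bounded independently of $j$. By semicontinuity $-\log\|Q\|$ is $\theta$-integrable, so $\theta\{Q=0\}=0$.
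\end{proof}

\subsection{Random disks}

Remove from $\cX$ the preimages of $0,1,\infty$ under those functions among $\tau_1,\dots,\tau_s,a,b$ that are non-constant. We get a hyperbolic surface $\cX^\circ\subset\cX'$. Each of its components has genus $\le\Delta$ and $O(\Delta)$ punctures. By the Gauss--Bonnet formula, its total area is $O(v)$.

Let $\Omega$ be the set of universal coverings $\varphi\colon\D\to\cX^\circ$ of its components. It is a finite union of quotients $\Gamma\backslash\operatorname{Aut}(\D)$. We give it the Haar measure $d\varphi$ whose image by $\varphi\mapsto\varphi(0)$ is the hyperbolic area $d\mathrm A$. For $\chi\in C_c(\D)$ put $\varphi_*\chi(x)=\sum_{\varphi(z)=x}\chi(z)$. Since $\operatorname{Aut}(\D)$ is unimodular, unfolding gives
\begin{equation}\label{eq:unfold}
\int_\Omega\varphi_*\chi(x)\,d\varphi=\int_\D\chi\,d\mathrm A\quad\text{for every }x\in\cX^\circ~.
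\end{equation}
Consequently, for any finite measure $\mu$ on $\cX^\circ$,
\begin{equation}\label{eq:unfold2}
\int_\Omega\langle\varphi^*\mu,\chi\rangle\,d\varphi=\mu(\cX^\circ)\int_\D\chi\,d\mathrm A~.
\end{equation}

Let $\cM$ be the set of holomorphic maps $(\gamma,\alpha,\beta)\colon\D\to(\p^1)^s\times\p^1\times\p^1$ such that each coordinate is constant or omits $0,1,\infty$, and such that $\gamma(\D)\subset\rat_d$ if $\gamma(0)$ is finite. By the theorems of Montel and Hurwitz, $\cM$ is compact for locally uniform convergence. Let $\cM'$ be the open subset where $\gamma(0)$ is finite. The measures $(\gamma,\alpha)^*T$ and $(\gamma,\beta)^*T$ on $\D$ vary continuously on $\cM'$.

Let $\mathbf P_j$ be the image of $d\varphi/v$ by $\varphi\mapsto(\tau,a,b)\circ\varphi$. These measures on $\cM$ have bounded mass, and we may assume that they converge to a measure $\mathbf P$.

\begin{lemma}\label{lem:ae}
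For $\mathbf P$-almost every $(\gamma,\alpha,\beta)\in\cM'$, the map $\gamma$ is constant, equal to some $f$, and $\lambda^\infty_a\,\alpha^*\mu_f=\lambda^\infty_b\,\beta^*\mu_f$.
\end{lemma}

\begin{lemma}\label{lem:theta}
Let $\chi\in C_c^\infty(\D)$ be non-negative, with $\int\chi\,d\mathrm A=1$. Then
\[\theta=\lambda_a^\infty\int_{\cM'}(\gamma,\alpha,\beta)_*\big(\chi\cdot(\gamma,\alpha)^*T\big)\,d\mathbf P~.\]
\end{lemma}

These lemmas finish the proof of Theorem~\ref{th:gap}. Take a triple $(f,\alpha,\beta)$ as in Lemma~\ref{lem:ae}, with $\alpha^*\mu_f\ne0$. Then $\alpha$ and $\beta$ are non-constant. The measure $\alpha^*\mu_f$ has no atoms, so its support contains a point where both maps are locally invertible. If $f$ is not exceptional, Theorem~\ref{th:JX} applies to the germ $\beta\circ\alpha^{-1}$. By analytic continuation, $(f,\alpha,\beta)$ then maps all of $\D$ into some $W_e$. The same holds by definition if $f$ is exceptional. Lemma~\ref{lem:theta} now shows that the probability measure $\theta$ is carried by $\bigcup_eW_e$. This contradicts Lemma~\ref{lem:null}.

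\begin{proof}[Proof of Lemma~\ref{lem:ae}]
Let $\omega$ be the Fubini--Study form and $\chi\in C_c^\infty(\D)$. By~\eqref{eq:unfold2},
\[\int\langle\gamma_l^*\omega,|\chi|\rangle\,d\mathbf P_j\lesssim\frac{\deg\tau}\Delta\le\varepsilon~.\]
The integrand is continuous on $\cM$, so $\gamma$ is constant $\mathbf P$-almost everywhere.

Next let $\sigma\colon\Omega\to[-1,1]$ be measurable with compact support, and set $\psi=\int_\Omega\sigma(\varphi)\,\varphi_*\chi\,d\varphi$. This is a smooth function with compact support in $\cX^\circ$. By~\eqref{eq:unfold}, its hyperbolic gradient is bounded by $\int|\nabla\chi|\,d\mathrm A$. Thus $\dir(\psi)\lesssim v$, uniformly in $\sigma$. Lemma~\ref{lem:equi} gives
\[\frac1v\int_\Omega\sigma(\varphi)\,\langle\varphi^*(\mu_a-\mu_b),\chi\rangle\,d\varphi=\frac1v\int\psi\,d(\mu_a-\mu_b)\lesssim\sqrt\varepsilon~.\]
Taking the supremum over $\sigma$, we get
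\[\int_{\cM'}\big|\langle\lambda_a(\gamma,\alpha)^*T-\lambda_b(\gamma,\beta)^*T,\chi\rangle\big|\,d\mathbf P_j\lesssim\sqrt\varepsilon~.\]
The integrands are continuous and non-negative, and they converge locally uniformly on the open set $\cM'$. So their limit vanishes $\mathbf P$-almost everywhere on $\cM'$. We conclude by letting $\chi$ range over a countable dense family.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:theta}]
Let $u$ be a smooth function with compact support on $\C^s\times\p^1(\C)^2$, and let $\psi=u\circ(\tau,a,b)\in C_c^\infty(\cX')$. Then
\[\dir(\psi)\lesssim[\KK:\Q](\deg\tau+\deg a+\deg b)\lesssim v~.\]
Lemma~\ref{lem:equi}, and~\eqref{eq:unfold2} applied to $\psi\mu_a$, give
\[\int u\,d\theta_j=\lambda_a\int_{\cM'}\big\langle(\gamma,\alpha)^*T,\ \chi\cdot u\circ(\gamma,\alpha,\beta)\big\rangle\,d\mathbf P_j+O(\sqrt\varepsilon)~.\]
At a point of $\cM\setminus\cM'$ some $\gamma_l$ is identically $\infty$, so the integrand vanishes near that point. It therefore extends continuously to $\cM$, and we may let $j\to\infty$.
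\end{proof}

\section{Propagation of small heights}\label{sec:prop}

In this section we fix a chart $Z$. Let $V\subset Z$ be an irreducible subvariety over $\Qb$ that meets $Z^\circ$. It has dimension $k\ge1$ and degree $D$, and we set $\delta=\delta(V)$.

\begin{proposition}\label{prop:prop}
There is a constant $C_0$ with the following property. Let $M\ge C_0\delta$ be an integer, and assume that
\[S=\{x\in V(\Qb),\ \hh(x)\le\log M/M\}\]
lies in no divisor of $V$ of degree $\le C_0MD$. Then there are $n\ge n_0$ with $M\le d^n\lesssim M$, a set $I$ as in Lemma~\ref{lem:big}, and a dense open set $V^\circ\subset V$, such that
\[\hh(x)\lesssim\log M/M\]
at every $x\in V^\circ(\Qb)$ where all the $f^n(c_i)$, $i\in I$, are roots of unity.
\end{proposition}

\begin{proof}
Let $n$ be the least integer with $d^n\ge C_1M$, where $C_1\ge d^{n_0}$ is a constant. Take $I$ as in Lemma~\ref{lem:big}, and set $b_i=f^n(c_i)$. From the family $w$ of Proposition~\ref{prop:basis}, extract $u=\hil_V(M)$ polynomials $w_1,\dots,w_u$ that are linearly independent on $V$. By Lemma~\ref{lem:hilb} we have $DM^k\lesssim u\le(M+1)^N$.

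\begin{lemma}\label{lem:indep}
If $C_1$ is large enough, the functions $w_\nu b^\alpha$, for $\nu\le u$ and $\alpha\in\N^I$, are linearly independent on $V$.
\end{lemma}

Fix such a $C_1$. We shall choose two integers $L$ and then $K$, and finally $C_0$, all depending only on $Z$. We assume $KM/L\ge2\kappa$. For an active critical point $c_j$, choose $m\ge0$ with
\[KM/L\le d^m\rho_j<dKM/L~,\]
and set $a=f^m(c_j)$.

\smallskip
\noindent{\bf 1. Counting dimensions.} Consider the products of one $w_\nu$, of a monomial of degree $K$ in each pair $\Phi_{i,n}$ with $i\in I$, and of a monomial of degree $L$ in the pair $\Phi_{j,m}$. There are $R=u(K+1)^k(L+1)$ such products. They are sections of
\[\cL=\cL_0+LB_{j,m},\qquad\cL_0=C_2MH+K\sum_{i\in I}B_{i,n}~,\]
where $C_2$ is an integer such that $\deg w_\nu\le C_2M$. We have $\cL_0\le O(KM)H$ by~\eqref{eq:B}, and $LB_{j,m}\cdot H^{k-1}\lesssim KMD$ by~\eqref{eq:rho}. As $B_{j,m}^2$ is numerically trivial, it follows that
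\[\cL\cdot H^{k-1}\lesssim KMD,\qquad\cL^k=\cL_0^k+kL\,B_{j,m}\cdot\cL_0^{k-1}\lesssim(KM)^kD~,\]
with constants independent of $K$ and $L$. By~\eqref{eq:h0}, our products span a space $E$ of functions on $V$ of dimension $r\lesssim(KM)^kD$. On the other hand $R\gtrsim L(KM)^kD$. We fix $L$ so that $R\ge2r$. From now on, constants that may depend on $K$ carry a subscript $K$.

\smallskip
\noindent{\bf 2. A relation of small height.} A non-zero element of $E$ vanishes on a divisor of $V$ of degree $\le\cL\cdot H^{k-1}$. If $C_0$ is large in terms of $K$, this divisor cannot contain $S$. So there are $r$ points of $S$ such that any element of $E$ vanishing at them is zero.

At a point $x\in S$ we have $h(x)\lesssim1$ by~\eqref{eq:hh}. Proposition~\ref{prop:basis} and~\eqref{eq:CS} then show that $w(x)$, $b_i(x)$ and $a(x)$ have height $O_K(\log M)$. The same holds for the vector of values of the $R$ products at $x$. Also $\log R=O_K(\log M)$.

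We now use the absolute Siegel lemma, which is a consequence of Zhang's theorem on successive minima, see~\cite[Theorem~5.2]{Zh} and~\cite[Lemme~4.7]{DP}. It implies that $r$ linear forms over $\Qb$ in $R\ge2r$ variables, each of projective height $\le\eta$, have a common non-trivial zero of projective height $\le\eta+\log R+1$. We get a linear relation between our products on $V$, whose vector of coefficients has height $O_K(\log M)$. If $\Phi_{j,m}=(a_0,a_1)$, we write it as
\[\sum_{l=0}^Lq_l\,a_0^{l}\,a_1^{L-l}=0~.\]
By Lemma~\ref{lem:indep}, the functions $q_l$ are not all zero on $V$. Let $V^\circ$ be the open set where, for each active $c_j$, they do not all vanish.

\smallskip
\noindent{\bf 3. Using the relation.} Let $x\in V^\circ(\Qb)$ be such that $h(b_i(x))=0$ for all $i\in I$. A root of a binary form has height at most that of the form plus $\log2$. Hence
\[h(a(x))\le h(q_0(x):\dots:q_L(x))+\log2\le h(w(x))+O_K(\log M)~.\]
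By~\eqref{eq:CS}, Proposition~\ref{prop:basis} and the choice of $m$, this gives
\[\frac{KM}{L}\cdot\frac{\hat h_{f_x}(c_j(x))}{\rho_j}\le O(M)\,\hc(x)+O_K(\log M)(1+h(x))~.\]
We sum over $j$ and use~\eqref{eq:hh}:
\[\hh(x)\le O\Big(\frac1K\Big)\hh(x)+O_K\Big(\frac{\log M}M\Big)(1+\hh(x))~.\]
Fix $K$ so that the first coefficient is at most $1/4$. Then take $C_0$ so large that the second one is at most $1/4$ too. We get $\hh(x)\lesssim\log M/M$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:indep}]
Take a non-trivial relation involving as few of the $b_i$ as possible. It involves at least one, say $b_i$, and we view it as a polynomial equation in $b_i$. By minimality its coefficients are not all zero on $V$. On a general fiber of $(b_l)_{l\ne i}$ they become polynomials in $t$ of degree $\lesssim M$, not all zero on any component. Over a function field, the height of a root is at most that of the polynomial. Hence $B_{i,n}\cdot X_i\lesssim M\,H\cdot X_i$. By~\eqref{eq:Xi} this means $d^n\lesssim M$, with a constant independent of $C_1$. This is impossible when $C_1$ is large.
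\end{proof}

\section{Slicing by curves of small genus}\label{sec:slice}

In this section we prove Theorem~\ref{thB}. We keep the notation of \S\ref{sec:prop}, and start with the version for points of small height.

\begin{theorem}\label{th:small}
There is a constant $C=C(Z)$ with the following property. Assume that the set $\{x\in V(\Qb),\ \hh(x)\le1/(C\delta)\}$ lies in no divisor of $V$ of degree $\le CD\,\delta\log\delta$. Then there are $k$ active critical points on $V$ such that every active critical point is related to one of them.
\end{theorem}

\subsection{The genus of a slice}

Take $n$ and $I$ as in Lemma~\ref{lem:big}, and fix $i\in I$. A \emph{slice} is a component of a fiber of the morphism $(f^n(c_l))_{l\in I\setminus\{i\}}\colon V'\to(\p^1)^{k-1}$. It is \emph{general} if it lies over a point $\zeta$ of a suitable dense open subset of $\A^{k-1}$. By the Stein factorization, the components of a general fiber are smooth and numerically equivalent. Their class is thus proportional to $X_i$.

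\begin{lemma}\label{lem:genus}
A general slice $X$ satisfies $\operatorname{genus}(X)\lesssim(\delta+n)\,H\cdot X$.
\end{lemma}

The equations of $X$ have degree about $d^n$. The point of the lemma is that only $n$ appears.

\begin{proof}
Write $\Phi_{l,n}=(p_l,q_l)$. Consider the $N-k$ polynomials of Lemma~\ref{lem:reduced}, and the $k-1$ polynomials $p_l-\zeta_lq_l$ for $l\in I\setminus\{i\}$. As $X$ is general, it is birational to its image in $\A^N$, and these $N-1$ equations have independent differentials at the generic point of this image. Choose linear coordinates such that $t_1$ has a pole at each point of $X$ at infinity. The Jacobian $J$ of Lemma~\ref{lem:jac} is then non-zero on $X$, and we consider the form
\[\eta=\frac{\prod_lq_l}{J}\,dt_1~.\]
The $q_l$ do not vanish at finite points of $X$, since $p_l=\zeta_lq_l$ there. By Lemma~\ref{lem:jac}, $\eta$ has no zero at these points.

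Let $x$ be a point at infinity, and use the norm $\exp(-\ord_x)$ on the function field of $X$. Let $\partial$ be a partial derivative on $\A^N$. Differentiating $\Phi_{l,m+1}=F_t(\Phi_{l,m})$ and using~\eqref{eq:null}, we get
\[\frac{\|\partial\Phi_{l,m+1}\|}{\|\Phi_{l,m+1}\|}\le\|t\|^{2\kappa}\max\Big\{1,\frac{\|\partial\Phi_{l,m}\|}{\|\Phi_{l,m}\|}\Big\}~.\]
Since $\|\Phi_{l,n}\|=|q_l|$, induction gives $|\partial(p_l-\zeta_lq_l)|\le\|t\|^{2\kappa(n+1)}|q_l|$. The other entries of the Jacobian matrix have norm $\le\|t\|^{N\delta}$. As $\ord_x(dt_1)<0$, we conclude that $\ord_x\eta\le O(\delta+n)\log\|t\|$. The numbers $\log\|t\|$ add up to $H\cdot X$ over the points at infinity. Since $\deg\eta=2\operatorname{genus}(X)-2$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{th:small}}

Set $\ell=C_4\delta$ and $M=\lceil C_3\,\ell\log\ell\rceil$, where $C_3\ge d$ and then $C_4\geq\max\{C_0,2\}$ will be chosen large in terms of $Z$. Note that $\ell\log M/M$ tends to $0$ as $C_3\to\infty$, uniformly in $\ell\ge3$. Once $C_3$ and $C_4$ are fixed we have $M\asymp\delta\log\delta$ and $\log M/M\asymp1/\delta$. So for $C$ large, our assumption implies that of Proposition~\ref{prop:prop}. Let $n$, $I$ and $V^\circ$ be given by that proposition. The implied constants below do not depend on $C_3$ or $C_4$.

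Let $c_j$ be an active critical point. Choose $m$ with $\ell\le d^m\rho_j<d\ell$, and set $a=f^m(c_j)$. For $C_4$ large, $B_{j,m}\cdot H^{k-1}\asymp\ell D$. Set $\beta=\sum_{i\in I}B_{i,n}$. Since $\beta-cd^nH$ is big, and $\beta$, $H$ and $B_{j,m}$ are nef,
\[(k-1)!\sum_{i\in I}B_{j,m}\cdot X_i=B_{j,m}\cdot\beta^{k-1}\ge(cd^n)^{k-1}B_{j,m}\cdot H^{k-1}~.\]
Together with~\eqref{eq:B} and~\eqref{eq:Xi}, this gives an index $i\in I$ such that
\[B_{j,m}\cdot X_i\asymp\ell\,H\cdot X_i~.\]
Choose $m'$ with $\ell\le d^{m'}<d\ell$, so that $m'\le n$, and set $b=f^{m'}(c_i)$. By~\eqref{eq:B} and~\eqref{eq:Xi}, for $C_4$ large,
\[B_{i,m'}\cdot X_i=d^{m'-n}B_{i,n}\cdot X_i+O(H\cdot X_i)\asymp\ell\,H\cdot X_i~.\]

Now let $X$ be a general slice for this index $i$, meeting $V^\circ$ and lying over a point $\zeta$ whose coordinates are roots of unity. The union of these slices is Zariski dense in $V'$. Let $\tau\colon X\dashrightarrow\rat_d$ be given by $t\mapsto f_t$, and set $\Delta=\ell\,H\cdot X$. By what precedes and Lemma~\ref{lem:genus},
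\begin{equation}\label{eq:check1}
\deg a\asymp\deg b\asymp\Delta,\qquad\deg\tau\lesssim\frac\Delta\ell,\qquad\operatorname{genus}(X)\lesssim\frac{\delta+\log M}{\ell}\,\Delta~.
\end{equation}
The function $f^n(c_i)$ is non-constant on $X$ by~\eqref{eq:Xi}. It is thus a root of unity at infinitely many points $x$ of $X$ over $V^\circ$. At these points $\hh(x)\lesssim\log M/M$, and therefore
\begin{equation}\label{eq:check2}
h(\tau(x))\lesssim1,\qquad\hat h_{\tau(x)}(a(x))+\hat h_{\tau(x)}(b(x))\lesssim\ell\,\hh(x)\lesssim\frac{\ell\log M}M~.
\end{equation}

The first estimates of~\eqref{eq:check1} and~\eqref{eq:check2} determine a constant $A=A(Z)$. Let $\varepsilon$ and $e$ be given by Theorem~\ref{th:gap}. We choose $C_3$ so that the sum of the two canonical heights in~\eqref{eq:check2} is at most $\varepsilon$. We then choose $C_4$ so that $\deg\tau\le\varepsilon\Delta$ and $\operatorname{genus}(X)\le\Delta$. This is possible because $\log M\lesssim\log C_3+\log\ell$.

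By Theorem~\ref{th:gap}, $(f,a,b)$ maps each of our slices into $W_e$. The integer $e$ does not depend on the slice, and $W_e$ is closed. So all of $V$ is mapped into $W_e$. As $Z$ avoids $\cE$, the points $a$ and $b$ are related over the function field of $V$. Hence $c_j$ is related to $c_i$. \qed

\subsection{Proof of Theorem~\ref{thB}}

Constants now depend only on $\Lambda$. It is clear that (1) implies (2).

The implication (3)$\Rightarrow$(1) is due to DeMarco~\cite[\S6.4]{DeM}, and we recall the argument. Let $c$ be related to an active point $c_i$. All but finitely many points of the orbit of $(c,c_i)$ lie on a curve that is finite over the second factor. So, on a dense open set of parameters, $c$ is preperiodic whenever $c_i$ is. By~\cite[Theorem~1.6]{DeM}, in a family of dimension $k$ in moduli, the parameters at which $k$ given marked points are preperiodic are Zariski dense. Hence $V$ is special.

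Assume (2). If $V$ is mapped into $\cE$, it is a curve of Latt\`es maps. No critical point is then active, and (3) holds. Otherwise, a polynomial $Q_0$ of bounded degree vanishes on the preimage of $\cE$ but not on $V$.

We claim that $V$ is defined over $\Qb$. Let $Y$ be a set defined by equations of degree $\le\delta$, of which $V$ is a component. Expand these equations in a basis of $\C$ over $\Qb$. We get equations over $\Qb$, of degree $\le\delta$, for a set $Y_0\subset Y$ with the same algebraic points as $Y$. By Thurston's theorem, their products with $Q_0$ vanish at all PCF points of $V$. By (2), $V\subset Y_0$. So $V$ is a component of $Y_0$, which proves the claim.

By Noetherian induction, there are finitely many charts $Z$, finite surjective morphisms $\pi\colon Z\to U$ onto locally closed subsets of $\Lambda$, and dense open sets $U^\circ\subset U$ with $\pi^{-1}(U^\circ)\subset Z^\circ$, such that the sets $U^\circ$ cover $\Lambda$ up to a finite set and the preimage of $\cE$. Choose one for which $V\cap U^\circ$ is dense in $V$. Let $\tilde V$ be a component of $\pi^{-1}(V)$ that maps onto $V\cap U$. It is a component of $\pi^{-1}(Y)$, so $\delta(\tilde V)\lesssim\delta$. By B\'ezout's inequality $\deg\tilde V\lesssim\deg V$.

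Suppose that (3) fails. By Theorem~\ref{th:small}, the PCF points of $\tilde V$ lie in a divisor of degree $\lesssim\deg V\cdot\delta\log\delta$. The closure of its image is a divisor of $V$ with the same bound on the degree. By Lemma~\ref{lem:hilb}, it lies in a hypersurface of degree $\lesssim\delta\log\delta$ that does not contain $V$. The other PCF points of $V$ lie in the fixed closed set $\overline U\setminus U^\circ$, hence in a hypersurface of bounded degree that does not contain $V$. For $C$ large, this contradicts (2). \qed

\section{Counting special subvarieties}\label{sec:count}

In this section we deduce Theorems~\ref{thA} and~\ref{thC} from Theorem~\ref{thB}.

\subsection{Proof of Theorem~\ref{thA}}

A curve of degree $D$ is cut out by equations of degree $\le D$. If it is not special, its PCF points lie on a hypersurface of degree $O(D\log D)$ that does not contain it. B\'ezout's theorem gives the upper bound.

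For the lower bound, let $m=D(D+3)/2$. The $m$-tuples of points of $\A^2$ through which passes a unique curve of degree $D$, this curve being irreducible, contain a dense open subset of $(\A^2)^m$ defined over $\Q$. PCF points are Zariski dense in $\poly_3$. So this open set contains a tuple made of $m-1$ PCF points and one point with algebraically independent coordinates. The curve through these points is not defined over $\Qb$. It has finitely many algebraic points, and is not special. \qed

\subsection{Proof of Theorem~\ref{thC}}

We may assume $Y\neq\Lambda$, since the case $Y=\Lambda$ concerns one fixed set. Let $\delta_0\lesssim\delta$ be an integer that bounds $\delta$ and the degrees of a system of equations of $\Lambda$. Set $\delta_{s+1}=\lceil C\delta_s\log\delta_s\rceil$, with $C\ge2$ as in Theorem~\ref{thB}. Then $\delta_s\lesssim\delta(\log\delta)^s$ for $s\le n$.

\begin{lemma}\label{lem:descent}
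Let $V\subset\Lambda$ be irreducible of codimension $i<n$, and not contained in a special subvariety of $Y$. Then some polynomial of degree $\le\delta_i$ vanishes at the PCF points of $V\cap Y$ but not on $V$.
\end{lemma}

We define finite families $\mathcal V_i$ of irreducible subvarieties of codimension $i$, starting from $\mathcal V_0=\{\Lambda\}$. Intersect each $V\in\mathcal V_i$ that is not contained in a special subvariety of $Y$ with the hypersurface given by the lemma. Let $\mathcal V_{i+1}$ consist of all components so obtained. By B\'ezout's theorem, the total degree of $\mathcal V_j$ is at most
\[\deg\Lambda\cdot\delta_0\cdots\delta_{j-1}\lesssim\delta^j(\log\delta)^{j(j-1)/2}~.\]

Let $\Sigma$ be a component of the closure of the PCF points of $Y$, that is, a maximal special subvariety of $Y$. Suppose that $\Sigma\subset V\in\mathcal V_i$. If $V$ lies in a special subvariety of $Y$, then $V=\Sigma$ by maximality. Otherwise $i<n$, and $\Sigma$ lies in a member of $\mathcal V_{i+1}$. Hence $\Sigma$ belongs to $\mathcal V_j$, where $j$ is its codimension. This proves the upper bound.

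If $\Lambda$ is special, we can find $\hil_\Lambda(\delta-1)\gtrsim\delta^n$ PCF points that impose independent conditions on polynomials of degree $\le\delta-1$. Such a finite set is cut out by equations of degree $\le\delta$. The exponent $n$ is therefore optimal. \qed

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
If $V\not\subset Y$, take an equation of $Y$. So assume that $V\subset Y$ and that the conclusion fails. For $s\le i$, let $Y_s$ be the zero set of all polynomials of degree $\le\delta_s$ that vanish at the PCF points of $V$. Then $V\subset Y_i\subset\dots\subset Y_0\subset Y$.

Let $s<i$, and let $W$ be a component of $Y_s$ that contains $V$. It is not special, and $\delta(W)\le\delta_s$. By Theorem~\ref{thB}, a polynomial of degree $\le\delta_{s+1}$ vanishes at its PCF points but not on $W$. Hence $W\not\subset Y_{s+1}$. So the largest dimension of a component of $Y_s$ containing $V$ drops at each step. It is at most $n-1$ for $s=0$, hence at most $n-1-i$ for $s=i$. This is absurd, since $\dim V=n-i$.
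\end{proof}

\end{document}
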